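\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fF}{\mathfrak{F}}
\DeclareMathOperator{\sech}{sech}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for perturbations of KdV]{Soliton resolution for non-integrable perturbations of KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}

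\begin{abstract}
We prove soliton resolution for the equation $\partial_t u+\partial_x^3u+\partial_xf(u)=0$ whenever $f''$ is uniformly close to a nonzero constant and the odd part of $f$ is zero or defocusing. Every $H^1$ solution is asymptotic, uniformly on the line as $t\to\infty$, to a finite or infinite sum of diverging solitons. There is no smallness, decay or spectral assumption on the data, and the class of nonlinearities does not depend on the solution. As consequences we obtain asymptotic stability of solitons on the whole line for perturbations in the energy space, and soliton resolution for all small solutions with nonlinearities such as $u^2\pm u^4$. The proof rests on a monotonicity formula along left-moving rays, and on the fact that whatever lies behind the leading soliton can only accelerate it.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

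We study the long time behavior of real solutions of the generalized Korteweg--de Vries equation
\begin{equation}\label{gKdV}\tag{gKdV}
\partial_t u+\partial_x^3u+\partial_x f(u)=0,\qquad u(0)=u_0\in H^1(\R),
\end{equation}
with a nonlinearity in the class
\[
\cF_\delta=\Big\{f\in C^\infty(\R):\ f(0)=f'(0)=0,\ \ \sup_\R|f''-6|\le\delta\Big\},\qquad 0\le\delta\ll1 .
\]
The case $\delta=0$ is the KdV equation. For $\delta>0$ the class contains non-integrable equations, for instance the one with $f(u)=3u^2+\delta(1-\cos u)$. For each $c>0$ there is a soliton $Q_c(x-ct)$, where $Q_c$ is the positive, even, decaying solution of $Q_c''+f(Q_c)=cQ_c$. For KdV it is
\[
Q^0_c(x)=\tfrac c2\sech^2\big(\tfrac{\sqrt c}{2}x\big),\qquad\text{and we write } Q^0=Q^0_1 .
\]
We shall show that, under a sign condition on the odd part of $f$, the solitons are the only part of a solution that fails to decay.

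With $F(u)=\int_0^uf$, the mass $\int u^2$ and the energy $\int(u_x^2-2F(u))$ are conserved, so all solutions are global and bounded in $H^1$. For $\sigma>0$, the change of units
\begin{equation}\label{scaling}
u\mapsto\sigma^{-1}u(\sigma^{-3/2}t,\sigma^{-1/2}x),\qquad f\mapsto\sigma^{-2}f(\sigma\,\cdot)
\end{equation}
preserves $\cF_\delta$. It divides speeds by $\sigma$ and masses by $\sigma^{3/2}$.

\subsection{Known results}

\subsubsection*{Soliton resolution}
The soliton resolution conjecture predicts that solutions of a dispersive equation split into solitons and decaying radiation; see \cite{TaoSurvey}. For KdV with rapidly decaying data this follows from inverse scattering \cite{ES,DVZ}. Infinitely many solitons can appear when the data decay slowly \cite{Eck}. Integrability has also led to proofs for mKdV with generic weighted data \cite{CL} and for the Benjamin--Ono equation \cite{GGM}. Among non-integrable models, the conjecture is known for radial energy-critical waves, starting with \cite{DKM}, by arguments that use the finite speed of propagation.

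Whether the picture given by inverse scattering survives a perturbation of the equation was studied by Deift and Zhou \cite{DZ}. They treated the defocusing cubic Schr\"odinger equation, which has no solitons, with weighted data and a perturbation whose size depends on the data. For \eqref{gKdV}, soliton collisions are in general inelastic \cite{MMcol,Mun}, so the spectral data of KdV cease to be conserved.

\subsubsection*{Stability of solitons}
For non-integrable equations of KdV type, the available descriptions concern solutions close to one soliton or to several well separated ones. Asymptotic stability in a region $x>\sigma t$, $\sigma>0$, is due to Pego and Weinstein \cite{PW} in exponentially weighted spaces, and to Martel and Merle \cite{MM1,MM2} in $H^1$. See \cite{MMT,Fri} for multi-solitons. A description on the whole line was obtained in \cite{Miz1,TaoQuartic,KM} for powers between $3$ and $5$. Germain, Pusateri and Rousset \cite{GPR} reached the cubic case, for localized perturbations and without using integrability. Their paper is the starting point of the present one.

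These whole-line results treat the radiation as a perturbation of a linear wave. This is not possible for a quadratic nonlinearity: even for small localized data, linear decay lasts in general only for a finite time \cite{IKT}. The closest result for non-integrable quadratic equations seems to be that of Mu\~noz and Ponce \cite{MP}. They prove decay in the region $|x|\lesssim t^{1/2}/\log t$ for small solutions that are assumed to stay bounded in $L^1$. We know of no earlier description on the whole line in this case, even for small Schwartz data.

\subsection{Main results}
The sign condition mentioned above is
\begin{equation}\label{D}\tag{D}
f''(u)\le f''(-u)\qquad\text{for }u\ge0 .
\end{equation}
It holds for every even $f$, and it is preserved by \eqref{scaling}. The first theorem says that nothing coherent survives at zero or negative speed.

\begin{theorem}[Decay of the radiation]\label{thm1}
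There is $\delta_0>0$ such that, if $f\in\cF_{\delta_0}$ satisfies \eqref{D}, every solution of \eqref{gKdV} obeys
\[
\lim_{\sigma\downarrow0}\ \limsup_{t\to\infty}\|u(t)\|_{L^\infty(x\le\sigma t)}=0 .
\]
\end{theorem}

The second theorem is our main result.

\begin{theorem}[Soliton resolution]\label{thm2}
There is $\delta_0>0$ with the following property. Let $f\in\cF_{\delta_0}$ and $u_0\in H^1(\R)$. Then there are $N\in\{0,1,\dots,\infty\}$, a nonincreasing sequence of $N$ speeds $c_j>0$ with $\sum_j\|Q_{c_j}\|_{L^2}^2\le\|u_0\|_{L^2}^2$, $C^1$ trajectories $X_j$ with
\[
\dot X_j(t)\to c_j,\qquad X_j(t)-X_{j+1}(t)\to\infty\qquad(t\to\infty),
\]
and a nondecreasing integer valued function $N(t)\to N$, such that the remainder $\mathcal R$ in
\[
u(t,x)=\sum_{j=1}^{N(t)}Q_{c_j}\big(x-X_j(t)\big)+\mathcal R(t,x)
\]
has the following properties.
\begin{itemize}
\item[(i)] For every $\sigma>0$, $\|\mathcal R(t)\|_{L^2\cap L^\infty(x>\sigma t)}\to0$ as $t\to\infty$.
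\item[(ii)] If $f$ satisfies \eqref{D}, then $\|\mathcal R(t)\|_{L^\infty(\R)}\to0$ as $t\to\infty$.
\end{itemize}
\end{theorem}

For small solutions no closeness to KdV has to be assumed.

\begin{corollary}[Small solutions]\label{cor1}
Let $f$ be smooth with $f(0)=f'(0)=0$ and $f''(0)>0$. Suppose that \eqref{D} holds for small $u\geq 0$, as is the case if $f$ is even or if $f'''(0)<0$. Then all the conclusions of Theorem \ref{thm2} hold when $\|u_0\|_{H^1}$ is small enough.
\end{corollary}

The case $f''(0)<0$ reduces to this one by $u\mapsto-u$. We also obtain a quadratic counterpart of the stability theorem of \cite{GPR}, with no weights.

\begin{corollary}[Asymptotic stability on the whole line]\label{cor2}
Let $f\in\cF_{\delta_0}$ satisfy \eqref{D}, and let $c,\e>0$. If $\|u_0-Q_c\|_{H^1}$ is small enough, then Theorem \ref{thm2} holds with $N\ge1$, $|c_1-c|\le\e$ and $\sum_{j\ge2}c_j^{3/2}\le\e$.
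\end{corollary}

\begin{remark}
The number $\delta_0$ is absolute. For a fixed equation, Theorem \ref{thm2} covers data that produce arbitrarily many collisions, and the solution need not stay close to any solution of KdV.
\end{remark}

\begin{remark}
Condition \eqref{D} cannot be dropped from Theorem \ref{thm1} or from (ii). The focusing Gardner equation, $f(u)=3u^2+u^3$, has left-moving breathers of arbitrarily small amplitude \cite{Ale}. Modifying this $f$ away from $0$ gives a counterexample in $\cF_\delta$ for every $\delta>0$.
\end{remark}

\begin{remark}
We obtain no rate of decay and no asymptotic profile for $\mathcal R$. The value of $\delta_0$ comes from compactness and is not explicit. The pure power $f(u)=u^4$ is not covered.
\end{remark}

\subsection{Ideas of the proof}

\subsubsection*{Decay of the radiation}
A linear wave of frequency $\sqrt s$ travels at speed $-3s$. We show that the flux of the conserved density $u_x^2-su^2-2F(u)$ across rays of that speed is coercive, for functions of any size. This is related to Tao's formula for defocusing equations \cite{TaoTwo}, according to which energy moves left faster than mass. Our equation has solitons, and the sign comes from a different inequality, Lemma \ref{lemflux}. We localize the formula in a parabolic window around the ray through a supposed concentration point. This gives decay for all times, and not only on average.

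\subsubsection*{Resolution into solitons}
We remove solitons one at a time, starting from the right. Three facts are used.
\begin{itemize}
\item Since $f(u)\gtrsim u^2$, a solution that is small ahead of a front obeys polynomial bounds behind it, whatever its total mass. The proof tests the equation against a linear weight, as in \cite{Pok,MP}. This lets us compare the solution with KdV near a front, uniformly in the data.
\item A solution of KdV, possibly of infinite mass, whose front moves at constant speed has a soliton at that front. Here we use the Lax pair and the Miura map, the latter in the spirit of \cite{MV,BK}.
\item Since $f$ is convex, anything behind an isolated soliton pushes it forward. For a pair of solitons this repulsion is known \cite{Miz3}. We prove it for an arbitrary solution behind, using the weighted estimates of \cite{PW} and Mizumachi's splitting \cite{Miz2,MT}, which is also used in \cite{GPR}.
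\end{itemize}
It follows that a leading soliton either stays isolated forever, or is succeeded by one that is faster by a fixed factor. The mass bounds the speeds, so the second alternative cannot repeat indefinitely.

\subsubsection*{Organization of the paper}
Theorem \ref{thm1} is proved in Section \ref{secrad}. Section \ref{secfront} contains the a priori bounds and the comparison with KdV. Theorem \ref{thm2} and its corollaries are proved in Section \ref{secsol}. Two linear lemmas are left to the appendix.

\subsection{Notations and standard facts}
We write $X\lesssim Y$ for $X\le CY$, with subscripts showing what $C$ depends on, and $X\sim Y$ for $X\lesssim Y\lesssim X$. The letter $\nu$ denotes small absolute constants. We always take $\delta$ small. The mass to the right of a point is
\[
M_w(t,x)=\int_x^\infty w(t,x')^2\,dx' .
\]
We fix $a=11/20$ and set $\|w\|_{L^p_a}=\|e^{ay}w(y)\|_{L^p}$. Note that $1/2<a<1/\sqrt3$.

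The relation $(Q_c')^2=cQ_c^2-2F(Q_c)$ gives, uniformly for $f\in\cF_\delta$ and $c\in[1/2,2]$,
\begin{equation}\label{Qfacts}
Q_c\sim e^{-\sqrt c|y|},\qquad |Q_c'|\le\sqrt c\,Q_c,\qquad Q_c'\gtrsim Q_c\ \text{ for }y\le-1,\qquad|\partial_cQ_c|\lesssim(1+|y|)Q_c .
\end{equation}
As $\delta\to0$, the functions $Q_c$, $Q_c'$, $\partial_cQ_c$ converge locally uniformly to their KdV counterparts. In particular $\int Q_c\partial_cQ_c\sim1$. Other speeds are reached by \eqref{scaling}. The height $\|Q_c\|_{L^\infty}\sim c$ is continuous and increasing in $c$.

We use the $H^1$ Cauchy theory of \cite{Kato,KPV} (see also \cite{MM2}). It includes the smoothing effect $u_{xx}\in L^\infty_xL^2_t$ locally in time, and it allows a source term $h\in L^1_{\rm loc}H^1$. If $\partial_tw+\partial_x^3w+\partial_xf(w)=h$, Kato's identity reads
\begin{equation}\label{kato}
\frac d{dt}\int\Phi w^2=\int(\Phi_t+\Phi_{xxx})w^2-\int\Phi_x\big(3w_x^2-2wf(w)+2F(w)\big)+2\int\Phi hw .
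\end{equation}
A \emph{bounded solution} is a distributional solution of the equation in \eqref{gKdV} that belongs to $L^\infty(\R;H^1)$. By mollification, \eqref{kato} holds for bounded solutions. If $t_n\to\infty$, a subsequence of $u(t_n+\cdot,x_n+\cdot)$ converges locally uniformly to a bounded solution, which we call a \emph{profile} at $(t_n,x_n)$.

\section{Decay of the radiation}\label{secrad}

In this section $f$ satisfies \eqref{D}. Fix $s\ge0$ and put $\Gamma(u)=uf(u)-2F(u)$,
\begin{gather*}
Y=u_{xx}+su,\qquad d(u)=Y^2+u^4,\qquad e(u)=u_x^2-su^2-2F(u),\\
\Psi(u)=3Y^2+4f(u)Y+f(u)^2-2s\Gamma(u).
\end{gather*}
With $w=u_{xx}+f(u)$, the local conservation laws are $\partial_t(u^2)=-\partial_x(2uw-u_x^2-2F)$ and $\partial_t(u_x^2-2F)=\partial_x(w^2-2u_xw_x)$. Together they give
\begin{equation}\label{conslaw}
(\partial_t-3s\partial_x)e(u)=\partial_x\Psi(u)-\partial_x^3\big(u_x^2+2F(u)+2su^2\big).
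\end{equation}

\subsection{Coercivity of the flux}
We start with the case $f(u)=3u^2$.

\begin{lemma}\label{lemflux}
For all $s\ge0$ and $u\in H^2(\R)$,
\[
\int\big(3Y^2+12u^2Y+9u^4-2su^3\big)\,dx\ge\frac1{15}\int u^4\,dx .
\]
\end{lemma}

\begin{proof}
We may assume $u\in C_c^\infty$. Replace $u$ by $-u$, divide by $3$ and integrate by parts. The claim becomes $\int(L-\frac1{45}u^4)\ge0$, where
\[
L=u_{xx}^2+(8u-2s)u_x^2+\big(su-\tfrac53u^2\big)^2+\tfrac29u^4 .
\]
Where $u_x=0$ the integrand is nonnegative. It is therefore enough to prove the inequality on each component $I$ of $\{u_x\ne0\}$. Let $U\ge\sup_Iu$, $\beta\in\R$ and $\rho=u_x^2/(U-u)\geq 0$. Since $\partial_x(\rho u_x)=3\rho u_{xx}+\rho^2$, we have on $I$
\begin{multline}\label{square}
L-\tfrac1{45}u^4+\partial_x\Big[\big(2su-\tfrac{10}3u^2+\beta\rho\big)u_x\Big]
=\big(u_{xx}+su-\tfrac53u^2+\tfrac32\beta\rho\big)^2\\
+\big(\beta-\tfrac94\beta^2\big)\rho^2+\Big(\tfrac43U-3\beta s+\big(5\beta-\tfrac43\big)u\Big)u\rho+\tfrac15u^4 .
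\end{multline}
At both ends of $I$ we have $u_x=0$, and therefore $\rho\le2\|u_{xx}\|_{L^\infty}$ on $I$. So the total derivative integrates to zero.

If $\sup_Iu\le s$, take $U=s$ and $\beta=4/9$. The second line of \eqref{square} is then $\frac89u^2\rho+\frac15u^4\ge0$.

Otherwise take $U=\sup_Iu>s$ and $\beta=2/5$. By scaling we may assume $U=1$. The second line is now
\begin{equation}\label{rest}
\tfrac1{25}\rho^2+\tfrac23u(\lambda+u)\rho+\tfrac15u^4,\qquad\lambda=2-\tfrac95s\in(0,2].
\end{equation}
It can be negative only where $-\lambda<u<0$. If $u$ takes such values on $I$, it also takes all values in $(0,1)$. On that part of $I$ we use $\lambda+u\ge(\lambda+1)u$ and the arithmetic-geometric mean inequality. Its contribution to the integral of \eqref{rest} is at least
\[
2\sqrt{\tfrac2{15}(\lambda+1)}\int_0^1\frac{u^3\,du}{\sqrt{1-u}}=\frac{64}{35}\sqrt{\tfrac2{15}(\lambda+1)}\ge0.57\,\lambda .
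\]
Where $u=-w\in(-\lambda,0)$, we use $K\rho-\frac1{25}\rho^2\le\frac{10}{3\sqrt3}K^{3/2}\sqrt\rho$ with $K=\frac23w(\lambda-w)$, together with $\sqrt\rho=|u_x|(1+w)^{-1/2}\le|u_x|(1-w/5)$. The loss is at most
\[
\frac{20\sqrt2}{27}\int_0^\lambda\big(w(\lambda-w)\big)^{3/2}\Big(1-\frac w5\Big)dw=\frac{5\sqrt2\,\pi}{288}\lambda^4\Big(1-\frac\lambda{10}\Big)\le0.5\,\lambda .
\]
The gain exceeds the loss.
\end{proof}

Next we perturb and localize. Let $\theta_R(x)=\sech(x/R)$.

\begin{lemma}\label{lemloc}
There are $R_s\ge1$ and $C_s$ such that, for $R\ge R_s$ and $u\in H^1$ with $\int\theta_Ru_{xx}^2<\infty$,
\[
\int\theta_R\Psi(u)\ge\nu\int\theta_R\,d(u)-C_sR^{-2}\|u\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Since $\Gamma''=uf''$, condition \eqref{D} makes the even part of $\Gamma$ nonpositive. The odd part $\Gamma_o$ satisfies $|\Gamma_o'(u)-3u^2|\le\delta u^2$. Let $\tau=\pi/\sqrt s$, with $\tau=0$ if $s=0$, and define
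\[
\widetilde\Psi(u)(x)=3Y^2+4f(u)Y+f(u)^2-s\big[\Gamma_o(u(x))+\Gamma_o(u(x+\tau))\big].
\]
For $s>0$ we have $s\,(u(x)+u(x+\tau))=\int_0^\tau\sqrt s\sin(\sqrt s\,y)Y(x+y)\,dy$, and the kernel has $L^1$ norm $2$. Hence, if $G$ is odd and $|G'(u)|\le Ku^2$, then for every interval $I$
\[
s\int_I\big|G(u(x))+G(u(x+\tau))\big|\,dx\lesssim K\int_{I+[0,\tau]}d(u).
\]
Taking $G=\Gamma_o$ gives
\begin{equation}\label{psiloc}
\int_I|\widetilde\Psi(u)|\lesssim\int_{I+[0,\tau]}d(u).
\end{equation}
Taking $G=\Gamma_o-u^3$ shows that $\int\widetilde\Psi(u)$ differs from the left side in Lemma \ref{lemflux} by $O(\delta)\int d(u)$. Taking $G=u^3$, and keeping the factors $\|u^2\|_{L^2}$ and $\|Y\|_{L^2}$ separate, shows that this left side is also at least $\int(Y^2-Cu^4)$. So for small $\delta$
\begin{equation}\label{psiglob}
\int\widetilde\Psi(u)\ge3\nu\int d(u),\qquad u\in H^2 .
\end{equation}

Let $l=R/K_1$, where $K_1$ is a large absolute constant, and take $R_s$ so large that $l\ge1+\tau$. For $b>0$ let $\chi$ be a cutoff at scale $l$, equal to $1$ for $|x|\le b+l$ and to $0$ for $|x|\ge b+2l$. Applying \eqref{psiloc} and \eqref{psiglob} to $\chi u$, we obtain
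\[
\int_{-b}^b\widetilde\Psi(u)\ge3\nu\int_{-b}^bd(u)-C\int_{||x|-b|<4l}\big(d(u)+l^{-2}(u^2+u_x^2)\big).
\]
Multiply by $-\theta_R'(b)$, which lies between $0$ and $\theta_R(b)/R$, and integrate in $b$. For large $K_1$ this gives $\int\theta_R\widetilde\Psi(u)\ge2\nu\int\theta_Rd(u)-CR^{-2}\|u\|_{H^1}^2$. Finally
\[
\int\theta_R(\Psi-\widetilde\Psi)\ge s\int\big(\theta_R(x-\tau)-\theta_R(x)\big)\Gamma_o(u)\ge-\frac{C_s}R\int\theta_R|u|^3\ge-\nu\int\theta_Ru^4-\frac{C_s}{R^2}\int u^2.\qedhere
\]
\end{proof}

\subsection{The monotonicity formula}
In the rest of this section, constants may depend on $s$ and on $\sup_t\|u(t)\|_{H^1}$. Since $e(u)=\frac12(u^2)_{xx}-uY-2F(u)$, every bounded smooth weight $\chi$ satisfies
\begin{equation}\label{ebound}
\Big|\int\chi\,e(u)\Big|\lesssim\|\chi''\|_{L^\infty}+\Big(\int\chi^2d(u)\Big)^{1/2}.
\end{equation}
Let $\phi(z)=\int_{-\infty}^z\sech$, and define
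\[
E(t;x_0,R)=\int\phi\Big(\frac{x+3st-x_0}R\Big)e(u)\,dx,\qquad
\cD(t;x_0,R)=\int\theta_R(x+3st-x_0)\,d(u)\,dx .
\]
The quantity $E$ is uniformly bounded.

\begin{lemma}\label{lemmono}
If $R(t)\ge R_s$ is Lipschitz, then
\[
\frac d{dt}E(t;x_0,R(t))+\frac\nu{2R}\,\cD(t;x_0,R)\le C\Big(\frac1{R^3}+\frac{\dot R^2}R\Big).
\]
The same holds for bounded solutions that belong to $L^2_{\rm loc}(\R;H^2)$.
\end{lemma}

\begin{proof}
In both cases \eqref{conslaw} is justified by mollification. With $z=(x+3st-x_0)/R$ it gives
\[
\frac{dE}{dt}=-\frac1R\int\sech(z)\Psi(u)+O(R^{-3})-\frac{\dot R}R\int z\sech(z)\,e(u).
\]
By \eqref{ebound}, the last term is $O(|\dot R|R^{-1}(R^{-2}+\cD^{1/2}))$. We conclude by Lemma \ref{lemloc} and Young's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We must show that $u(t_n,x_n)\to0$ whenever $t_n\to\infty$ and $x_n/t_n$ has a limit in $[-\infty,0]$. If the limit is $-\infty$, apply \eqref{kato} with a cutoff at scale $|x_n|$. It gives
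\[
\int_{x<x_n}u(t_n)^2\le\int_{x<x_n/2}u_0^2+\frac{Ct_n}{|x_n|}\to0,
\]
which suffices because $u$ is bounded in $H^1$. So we may assume that $a_n:=x_n+3st_n=o(t_n)$ for some $s\ge0$.

\subsubsection*{Step 1: Good times}
By Lemma \ref{lemmono}, the bounded function $E(t;0,\sqrt t)$ has derivative at most $Ct^{-3/2}$. It therefore has a limit $E_\infty$. Fix $\e>0$ and apply the lemma on $[t_n/4,3t_n]$ with the constant $R=\e t_n$. For large $n$ we find $t_n^-\in[t_n/4,t_n/2]$ and $t_n^+\in[2t_n,3t_n]$ with
\[
\cD(t_n^\pm;0,\e t_n)\lesssim\e .
\]
Fix $R_0\ge R_s$ and let $R_n(t)=(R_0^2+|t-t_n|)^{1/2}$. At $t=t_n^\pm$, consider the weight $\chi(y)=\phi((y-a_n)/R_n)-\phi(y/\sqrt t)$. It satisfies $\chi^2\lesssim\theta_{\e t_n}$ for large $n$, and $\|\chi''\|_{L^\infty}\to0$. So \eqref{ebound} gives
\[
E(t_n^\pm;a_n,R_n)=E_\infty+O(\sqrt\e)+o(1).
\]

\subsubsection*{Step 2: A space-time bound for the profile}
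Since $|\dot R_n|=1/(2R_n)$ and $\int R_n^{-3}dt\lesssim1/R_0$, Lemma \ref{lemmono} and Step 1 yield
\[
\int_{t_n^-}^{t_n^+}\cD(t;a_n,R_n)\,\frac{dt}{R_n}\lesssim\sqrt\e+o(1)+\frac1{R_0}.
\]
Let $\varphi$ be a profile at $(t_n,x_n)$. Letting $n\to\infty$ and then $\e\to0$, we get
\[
\int_{|t|<R_0^2}\int_{|x+3st|<R_0}d(\varphi)\,dx\,dt\lesssim1,
\]
uniformly in $R_0$. Thus $g(t):=\int d(\varphi(t))\,dx$ belongs to $L^1(\R)$.

\subsubsection*{Step 3: The profile vanishes}
Lemma \ref{lemmono} now applies to $\varphi$. With a constant $R$, and with \eqref{ebound} for the boundary terms, it gives for almost every $T$
\[
\int_{-T}^T\int\theta_R(x+3st)\,d(\varphi)\,dx\,dt\lesssim R\big(g(T)+g(-T)\big)^{1/2}+\frac1R+\frac T{R^2}.
\]
Choose $T\to\infty$ along a sequence with $T(g(T)+g(-T))\to0$, and take $R=K\sqrt T$. We obtain $\int g\lesssim K^{-2}$ for every $K$. Hence $\varphi=0$, and $u(t_n,x_n)\to0$. \qed

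\section{Fronts and the KdV limit}\label{secfront}

Condition \eqref{D} is not used again before Section \ref{secend}. We fix a small absolute constant $\alpha\in(0,1/2)$, so that $L^2$ norms of size $\sqrt\alpha$ are perturbative in \eqref{katosmall}, Lemma \ref{lemahead} and Lemma \ref{lemweyl}. Constants depending on $\alpha$ count as absolute.

\subsection{A priori bounds}
Fix a smooth $\chi$ with $\chi(z)=e^{z/2}$ for $z\le3$ and $\chi(z)=0$ for $z\ge4$. For a bounded solution $\varphi$ let
\[
I_D(t)=\int\chi^2(x/D)\,\varphi(t,x)\,dx .
\]
The constants in the next lemma do not depend on the size of $\varphi$.

\begin{lemma}\label{lemuniv}
Let $\varphi$ be a bounded solution with $M_\varphi(t,0)\le1$ for $t\le0$.
\begin{itemize}
\item[(i)] If $I_D(0)\le KD$ for all $D\ge1$, then for all $D\ge1$
\begin{equation}\label{univ}
\frac1{D^2}\int_{-D}^0M_\varphi(t,-D)\,dt+\frac1{D^3}\sup_{-D\le t\le0}M_\varphi(t,-D)+\frac1{D^4}\int_{-D}^0\int_{-D}^D\varphi_x^2\,dx\,dt\lesssim_K1 .
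\end{equation}
\item[(ii)] If $A\ge1$ and $M_\varphi(t,A+2t)\le1$ for $t\ge0$, then $I_D(0)\le K_0D$ for $D\ge A$, with $K_0$ absolute. Moreover \eqref{univ} holds with a constant depending only on $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta=\chi^2(\cdot/D)$ and $S=\int\zeta\varphi^2$, so that $I_D^2\lesssim DS$. We have $\dot I_D=\int\zeta'''\varphi+\int\zeta'f(\varphi)$ and $2\varphi^2\le f(\varphi)\le4\varphi^2$. At any time when $M_\varphi(t,3D)\le1$, it follows that
\[
\dot I_D\ge\frac SD-\frac CD\ge\nu\Big(\frac{I_D}D\Big)^2-C .
\]
This Riccati inequality holds on $[-2D,0]$. As $I_D$ does not blow up backward in time, we must have $I_D(-D)\ge-CD$. Integration gives
\begin{equation}\label{ric}
\int_{-D}^0M_\varphi(t,-D)\,dt\lesssim D^2+D\max(I_D(0),0).
\end{equation}
In case (ii) with $D\ge A$, the inequality also holds on $[0,D]$, and this forces $I_D(0)\le K_0D$. So in both cases the first term of \eqref{univ} is bounded as claimed. For $D<A$ in case (ii), we use the bound at $D=A$.

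The other two bounds follow from the first, and constants may now depend on it. Let $m_D(t)=\int(1+\tanh(x/D))\varphi^2$, so that $\int_{-D}^0m_D\lesssim D^2$. We have
\[
\int\sech^2(x/D)|\varphi|^3\lesssim\|\sech(x/D)\varphi\|_{L^\infty}\,m_{2D}.
\]
So \eqref{kato} and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{mD}
\dot m_D+\frac1D\int\sech^2(x/D)\varphi_x^2\le\frac CD\big(m_{2D}^{5/3}+m_{2D}\big).
\end{equation}
Let $\bar m(D)=\sup_{[-D,0]}m_D$. Integrating from a time in $[-2D,-D]$ at which $m_D\lesssim D$, we find
\[
\bar m(D)+\frac1D\int_{-D}^0\int_{-D}^D\varphi_x^2\lesssim D\big(1+\bar m(2D)^{2/3}\big).
\]
The number $m_*=\sup_{D\ge1}D^{-3}\bar m(D)$ is finite and satisfies $m_*\lesssim1+m_*^{2/3}$. Hence $m_*\lesssim1$, and \eqref{univ} follows.
\end{proof}

Now let $\varphi_k$ be bounded solutions with nonlinearities in $\cF_{\delta_k}$, $\delta_k\to0$. Suppose that, for some $A\geq 1$,
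\[
M_{\varphi_k}(t,0)\le2\alpha\quad(t\le0),\qquad M_{\varphi_k}(t,A+2t)\le2\alpha\quad(t\ge0).
\]
Lemma \ref{lemuniv}(ii) applies to $\varphi_k(\cdot+T,\cdot+A+2T)$ for each $T>0$. By the Aubin--Lions lemma a subsequence converges in $L^2_{\rm loc}(\R^2)$, and weakly in $L^2(-D,\infty)$ for all $t$ and $D$. The limit $q$ is weakly continuous in time and solves
\[
q_t+q_{xxx}+6qq_x=0 .
\]
We call it a \emph{KdV limit}. For $T,D\ge1$ it satisfies
\begin{equation}\label{qbounds}
\sup_{|t|\le T}M_q(t,-D)+\int_{-T}^T\|q(t)\|_{L^\infty(-D,D)}^2\,dt\lesssim_{A,T}D^3 .
\end{equation}
The bound on the integral comes from interpolating the first and third terms of \eqref{univ}.

\subsection{A spectral bound}
An eigenvalue $-\kappa^2$ of $-\partial_x^2-q$ should produce a soliton of speed $4\kappa^2$. The next lemma is a form of this principle that needs no decay at $-\infty$.

\begin{lemma}\label{lemspec}
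Let $q$ be a KdV limit, $\sigma\in[1,2]$ and $A\ge0$. If $M_q(t,A+\sigma t)\le2\alpha$ for $t\ge0$, then $-\partial_x^2-q(0)\ge-\sigma/4$ as a quadratic form on $C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $\sqrt\sigma/2<\kappa_0<\kappa_1\le1$ and a test function on which $-\partial_x^2-q(0)+\kappa_1^2$ is negative. For $\kappa\in[\kappa_0,\kappa_1]$ let $\psi_\kappa$ be the decaying solution of Lemma \ref{lemweyl}, and let $p=\kappa+\partial_x\psi_\kappa/\psi_\kappa$. By Sturm's theorem, $\psi_\kappa(0)$ has a zero in a compact interval independent of $\kappa$.

Let $[0,T(\kappa))$ be the maximal interval on which $\psi_\kappa(t)$ has a zero, and let $x_\kappa(t)$ be the largest zero. Zeros are simple, so they persist under perturbation. Therefore $x_\kappa(t)\to-\infty$ as $t\uparrow T(\kappa)$ if $T(\kappa)<\infty$. Constants below may depend on $q,A,\kappa_0,\kappa_1$, but not on $\kappa$.

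\smallskip\noindent\emph{The times $T(\kappa)$ are bounded.} Take $\vartheta\ge0$ supported in $(0,R)$, with $\int\vartheta=1$ and $\|\vartheta\|_{H^1}\lesssim R^{-1/2}$. Normalize $\psi_\kappa$ by $\int\vartheta(x-A)\log\psi_\kappa(0)=0$. By Lemma \ref{lemweyl}(i)--(ii),
\[
\frac d{dt}\int\vartheta(x-A-\sigma t)\log\psi_\kappa=\int\vartheta\,\big[(4\kappa^2-\sigma+2q)(\kappa-p)+q_x\big]=\kappa(4\kappa^2-\sigma)+O(R^{-1/2}).
\]
Fix $R$ large. Since $p$ is bounded for $x\ge A+\sigma t$, there is $\theta>0$ such that
\begin{equation}\label{growth}
\psi_\kappa(t,x)\gtrsim e^{\theta t}\qquad\text{for }0\le x-A-\sigma t\le1 .
\end{equation}
On the other hand, Lemma \ref{lemweyl}(iii) gives
\begin{equation}\label{G}
\int_{x_\kappa(t)}^\infty\psi_\kappa^2\lesssim1\qquad\text{for }0\le t<T(\kappa).
\end{equation}
Hence $T(\kappa)\lesssim1$.

\smallskip\noindent\emph{The zeros escape at well separated times.} Let $\kappa'<\kappa$ and $t<T(\kappa)$. We have
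\[
W:=\psi_\kappa\,\partial_x\psi_{\kappa'}-\psi_{\kappa'}\,\partial_x\psi_\kappa=(\kappa^2-\kappa'^2)\int_x^\infty\psi_\kappa\psi_{\kappa'} .
\]
By Sturm comparison, $x_{\kappa'}(t)$ exists and exceeds $x_\kappa(t)$. Suppose it is negative. On $(x_{\kappa'},0)$ both functions are positive, and $W\gtrsim\kappa-\kappa'$ by \eqref{growth}. The derivative of $\arctan(\psi_{\kappa'}/\psi_\kappa)$ is $W/(\psi_\kappa^2+\psi_{\kappa'}^2)$. So Cauchy--Schwarz and \eqref{G} give
\[
\frac\pi2\ge\int_{x_{\kappa'}}^0\frac{W\,dx}{\psi_\kappa^2+\psi_{\kappa'}^2}\gtrsim(\kappa-\kappa')\,x_{\kappa'}^2 .
\]
Thus $x_{\kappa'}\ge-D$ up to time $T(\kappa)$, where $D=C(\kappa-\kappa')^{-1/2}\ge1$. This zero must then travel from $-D$ to $-2D$ within the time $\tau=T(\kappa')-T(\kappa)$. By Lemma \ref{lemweyl}(iii) and \eqref{qbounds}, $D\lesssim\tau+\tau^{1/2}D^{3/2}$. Hence
\[
T(\kappa')-T(\kappa)\gtrsim D^{-1}\gtrsim(\kappa-\kappa')^{1/2}.
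\]
Dividing $[\kappa_0,\kappa_1]$ into $n$ equal parts, we get $T(\kappa_0)\gtrsim\sqrt n$ for all $n$. This is a contradiction.
\end{proof}

\subsection{Two consequences for small $\delta$}
First, a front that stays slow in the future cannot have a fast soliton or a large mass just behind it. It will be important that $B_1$ does not depend on $A$.

\begin{proposition}\label{propslow}
There is an absolute constant $B_1$ with the following property. Let $A\ge1$, $L\ge0$ and $1\le\sigma<c\le2$, and let $\delta$ be small enough in terms of these numbers. If a bounded solution satisfies
\[
M_\varphi(t,0)\le2\alpha\quad(t\le0),\qquad M_\varphi(t,A+\sigma t)\le2\alpha\quad(t\ge0),
\]
then
\[
M_\varphi(0,-D)\le B_1D^3\quad(D\ge1),\qquad\int Q_c(x+L)\varphi(0,x)\,dx<\int Q_c^2 .
\]
\end{proposition}

\begin{proof}
Take any sequence of such solutions $\varphi_k$ with $\delta_k\to0$, and pass to a KdV limit $q$. By Lemma \ref{lemspec} and the polynomial bounds,
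\[
\lim_k\int\vartheta^2\varphi_k(0)=\int\vartheta^2q(0)\le\int\Big(\vartheta_x^2+\frac\sigma4\vartheta^2\Big)
\]
whenever $\vartheta$ and $\vartheta_x$ decay exponentially.

For $\vartheta=\chi(\cdot/D)$ the convergence is uniform in $1\le D\le A$. So for large $k$ we have $I_D(0)\le CD$ in this range, with $C$ absolute. The range $D\ge A$ is covered by Lemma \ref{lemuniv}(ii). The first claim now follows from Lemma \ref{lemuniv}(i).

For the second claim take $\vartheta^2=Q^0_c(\cdot+L)$. Then $-\vartheta''+\frac c4\vartheta=\vartheta^3$. Since $\sigma<c$, the right side above is strictly less than $\int\vartheta^4=\int(Q_c^0)^2$. It remains to recall that $Q_c\to Q_c^0$ as $\delta\to0$, with the uniform bound \eqref{Qfacts}.
\end{proof}

Second, a front that touches an almost straight barrier carries a soliton.

\begin{proposition}\label{propcorner}
Given $C_0$, there are $L_0$ and $B_2$ such that the following holds for every $\Lambda\ge1$, once $\eta>0$ is small enough. Let $f\in\cF_\eta$ and $\lambda\in[0,\eta]$. Let $Z(t)=t+\lambda|t|$ for $t\ge-1/\eta$, and $Z(t)=Z(-1/\eta)$ for $t\le-1/\eta$. Suppose that a bounded solution satisfies
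\begin{gather*}
M_\varphi(0,0)\ge\alpha/4,\qquad M_\varphi(t,Z(t))\le\alpha\quad(t\in\R),\\
M_\varphi(t,Z(t)+L)^{1/2}\le2\eta+C_0e^{-3L/4}\quad(t\ge-1/\eta,\ L\ge0).
\end{gather*}
Then there are $t_*\in[-1/\eta,0]$ and $x_*$ with $|x_*-Z(t_*)|\le L_0$ such that
\[
\|\varphi(t_*,x_*+\cdot)-Q^0\|_{L^2(-\Lambda,\Lambda)}\le e^{-\Lambda},\qquad M_\varphi(t_*,x_*-D)\le B_2D^3\quad(D\ge1).
\]
\end{proposition}

\begin{proof}
Constants may depend on $C_0$. Lemma \ref{lemuniv}(ii) applies with $A=1$ to $\varphi(t+\cdot,Z(t)+\cdot)$ for every $t$. This gives the last bound for any $t_*$ and any $x_*$ within $L_0$ of $Z(t_*)$.

For the rest, take any sequence of such solutions $\varphi_k$ with $\eta_k\to0$. Pass to a KdV limit $q$, with $\varphi_k(t)\to q(t)$ in $L^2_{\rm loc}$ for almost every $t$. It suffices to find $\xi=O(1)$ and such times $t_j\to-\infty$ for which $q(t_j,t_j+\xi+\cdot)\to Q^0$ in $L^2_{\rm loc}$. For all $t\in\R$, $L\ge0$ and $D\ge1$,
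\begin{equation}\label{qcorner}
M_q(t,t)\le\alpha,\qquad M_q(t,t+L)\lesssim e^{-3L/2},\qquad M_q(t,t-D)\lesssim D^3 .
\end{equation}
By \eqref{mD}, the quantity $m_1$ for $\varphi_k$ has derivative at most $C$ on $[-1,0]$. Also $m_1(0)\ge\alpha/4$. So $m_1\ge\alpha/8$ on a fixed interval $[-\tau,0]$. The tails on both sides are small, and therefore for some $L=O(1)$
\begin{equation}\label{nontriv}
\int_{-1}^0\int_{-L}^Lq^2\,dx\,dt\gtrsim1 .
\end{equation}

Lemma \ref{lemspec}, applied to translates of $q$, gives $-\partial_x^2-q(t)\ge-1/4$ for all $t$. Hence $\psi=\psi_{1/2}$ has no zeros. Indeed, a zero would persist for some $\kappa>1/2$, and the part of $\psi_\kappa$ to the right of it would violate this bound. So $p=\frac12+\psi_x/\psi$ is defined on $\R^2$. The two equations for $\psi$ in Lemma \ref{lemweyl} become
\[
q=p-p^2-p_x,\qquad p_t+p_{xxx}+(3p^2-2p^3)_x=0 .
\]
For a cutoff $\vartheta$ we have $\int\vartheta^4(p_x+p^2)^2=\int\vartheta^4(p_x^2+p^4)-\frac83\int\vartheta^3\vartheta'p^3$. It follows that the integral of $p_x^2+p^4$ over a unit interval is at most $C(1+\int q^2)$, the last integral being over the doubled interval. Combine this with \eqref{qcorner} and Lemma \ref{lemweyl}(i). Uniformly in $t$, the local $H^1$ norms of $p(t,t+x)$ grow at most polynomially as $x\to-\infty$, and are $O(e^{-3x/4})$ as $x\to+\infty$. So
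\[
V(t)=\int e^{x-t}p^2\,dx
\]
is bounded, and Kato's identity for $p$ gives
\[
\dot V=-\int e^{x-t}\big(3p_x^2-4p^3+3p^4\big)=-3\int e^{x-t}\tilde q^{\,2},\qquad\tilde q:=p-p^2+p_x .
\]
Thus $V$ is nonincreasing, with a finite limit $V_-$ at $-\infty$. Take a cutoff $\vartheta$ equal to $1$ on $[-L,L]$. For $t\in[-1,0]$,
\[
\int\vartheta^2q^2=\int\vartheta^2q\,(p-p^2-p_x)\lesssim\|\vartheta^2q\|_{H^1}\big(V_-^{1/2}+V_-\big).
\]
By \eqref{nontriv} and \eqref{univ} we conclude that $V_-\sim1$.

Choose the times $t_j\to-\infty$ so that also $\int e^{x-t_j}\tilde q(t_j)^2\to0$. A subsequence of $p(t_j,t_j+\cdot)$ converges locally uniformly to a global solution of $p'=p^2-p$ with $\int e^xp^2=V_-$. This solution is $(1+e^{x-\xi})^{-1}$ with $e^\xi=V_-$. Since $q=2(p-p^2)-\tilde q$, we obtain $q(t_j,t_j+\cdot)\to Q^0(\cdot-\xi)$ in $L^2_{\rm loc}$.
\end{proof}

\section{Resolution into solitons}\label{secsol}

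Fix a solution $u$. We say that $(H_J)$ holds if there are $C^1$ functions $\tilde c_j>0$ and $X_j$, for $1\le j\le J$, defined for $t\ge T$, with the following properties. Set $Q_j=Q_{\tilde c_j(t)}(x-X_j(t))$ and $v_j=u-\sum_{i\le j}Q_i$. Then, as $t\to\infty$,
\begin{gather}
\tilde c_j\to c_j>0,\qquad X_{j-1}-X_j\to\infty\ \ (j\ge2),\qquad m_j:=|\dot X_j-\tilde c_j|+|\dot{\tilde c}_j|\to0,\label{H1}\\
\int_T^\infty\Big(m_j^2+\int Q_jv_j^2\,dx\Big)dt<\infty,\label{H2}\\
M_{v_j}(t,X_j(t)-L)\to0\quad\text{for every }L .\label{H3}
\end{gather}
The statement $(H_0)$ is empty, and $v_0=u$. Note that \eqref{H1} forces $c_1\ge\dots\ge c_J$.

\begin{proposition}\label{propind}
There is an absolute $\delta_0>0$ such that the following holds for $f\in\cF_{\delta_0}$. If $(H_J)$ holds, then either $M_{v_J}(t,\sigma t)\to0$ for every $\sigma>0$, or $(H_{J+1})$ holds with the same first $J$ solitons.
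\end{proposition}

\subsection{Proof of Proposition \ref{propind}}
Write $v=v_J$, $M=M_v$ and $S=\sum_{j\le J}Q_j$. A small absolute constant $\eta$, with $\eta^2\ll\alpha$, will be chosen in Step 4. We write $o(1)$ for quantities that tend to $0$ when the initial time of the interval under consideration tends to $\infty$. The rate may depend on $u$, $J$ and $\eta$. Constants in $\lesssim_u$ may depend on $u$ and $J$.

Steps 1--3 are written for fronts of speed about $1$. We shall apply them after a change of units \eqref{scaling}. All the estimates are uniform when the scaling parameter stays in a compact subset of $(0,\infty)$.

\subsubsection*{Step 1: Splitting of the remainder}
The function $v$ solves
\begin{equation}\label{forced}
\partial_tv+\partial_x^3v+\partial_xf(v)=h,
\end{equation}
where
\[
h=\sum_{j\le J}\Big[(\dot X_j-\tilde c_j)\partial_xQ_j-\dot{\tilde c}_j\,\partial_cQ_j-\partial_x\big(f(Q_j+v_j)-f(Q_j)-f(v_j)\big)\Big].
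\]
By local smoothing, $h\in L^2_{\rm loc}H^1$. We have $|f(Q_j+v_j)-f(Q_j)-f(v_j)|\lesssim Q_j|v_j|$. So \eqref{Qfacts} and \eqref{H2} give, for some $\beta\in L^2(T,\infty)$ and all $\vartheta\in H^1$,
\begin{equation}\label{hbound}
\Big|\int h\vartheta\Big|\le\beta(t)\Big(\int S(\vartheta^2+\vartheta_x^2)\Big)^{1/2},\qquad\Big|\int h\vartheta\Big|\lesssim_u\Big(\int S\vartheta^2\Big)^{1/2}.
\end{equation}
In particular, the profiles of $v$ are bounded solutions of the unforced equation. Next, $\|v_j\|_{L^2}^2=\|v_{j-1}\|_{L^2}^2-\|Q_j\|_{L^2}^2-2\int Q_jv_j$, and \eqref{H3} implies
\begin{equation}\label{masslimit}
\|v(t)\|_{L^2}^2\to\|u_0\|_{L^2}^2-\sum_{j\le J}\|Q_{c_j}\|_{L^2}^2 .
\end{equation}

From a time $t_0$ on we shall write $v=r+z$, where $r$ is another $H^1$ solution of \eqref{forced}, small in $L^2$. Then
\begin{equation}\label{eqz}
\partial_tz+\partial_x^3z+\partial_x\big(f(r+z)-f(r)\big)=0 .
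\end{equation}
This equation has no source term, and $f(r+z)-f(r)$ is $z$ times a function that is bounded on bounded time intervals. The usual estimate with truncated exponential weights \cite{Kato} shows that $e^{3x/4}z$ is continuous in time with values in $L^2$, provided it is in $L^2$ initially. This will always be the case.

Let $Y(t)$ be a Lipschitz curve with $\dot Y\ge1/4$, and let $\Theta_Y=1+\tanh((x-Y)/10)$. Then $|\partial_x^3\Theta_Y|\le\partial_x\Theta_Y/25$. As long as $\|r\|_{L^2}^2\le\alpha$, \eqref{kato} and the Sobolev inequality give
\begin{equation}\label{katosmall}
\frac d{dt}\int\Theta_Yr^2+\nu\int e^{-|x-Y|/5}(r^2+r_x^2)\le2\int\Theta_Yhr .
\end{equation}

\begin{lemma}\label{lemr}
Let $Z$ be Lipschitz on $[t_0,t_1]$, with $\dot Z\ge9/10$ and $M(t_1,Z(t_1))\ge\eta^2$. Suppose that $\|r(t_0)\|_{L^2}^2\le\alpha/2$, and that $\int_{x>Z}e^{x-Z}z^2\lesssim1$ on $[t_0,t']$ for some $t'\le t_1$. Then, for large $t_0$ and $t\in[t_0,t']$,
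\[
\|r(t)\|_{L^2}=\|r(t_0)\|_{L^2}+o(1),\qquad\int_{t_0}^t\int e^{-|x-Z|/5}r^2\lesssim\|r(t_0)\|_{L^2}^2+o(1).
\]
If $c_J\ge1/2$, then also $\int_{t_0}^t\int S(r^2+r_x^2)\lesssim_u1$.
\end{lemma}

\begin{proof}
By continuity we may assume $\|r\|_{L^2}^2\le\alpha$. We have $\frac d{dt}\int r^2=2\int hr$ and \eqref{katosmall}. So it suffices to show that $\int_{t_0}^t\int\Theta hr=o(1)$ for $\Theta=2$ and for $\Theta=\Theta_Z$. If $J=0$, then $h=0$.

Suppose $c_J\ge1/2$. Then \eqref{katosmall} applies with $Y=X_j$ for each $j$, and $Q_j\lesssim_ue^{-|x-X_j|/5}$. By \eqref{hbound}, the quantity $K^2=\int_{t_0}^t\int S(r^2+r_x^2)$ satisfies $K^2\lesssim_u1+\|\beta\|_{L^2}K$. Thus $K\lesssim_u1$, and $\int_{t_0}^t|\int\Theta hr|\lesssim_u\|\beta\|_{L^2(t_0,\infty)}=o(1)$.

Suppose $c_J<1/2$. By \eqref{H3} and the assumption at time $t_1$, the distance $X_J(t_1)-Z(t_1)$ tends to $\infty$ with $t_0$. Moreover $X_J-Z$ decreases at a rate at least $1/4$. Hence $\int_{t_0}^{t_1}e^{-\theta(X_J-Z)}dt=o(1)$ for every $\theta>0$. Now write
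\[
\Theta hr=2hv-h\big(2z+(2-\Theta)r\big).
\]
The first term integrates to $\|v(t)\|_{L^2}^2-\|v(t_0)\|_{L^2}^2$, which is $o(1)$ by \eqref{masslimit}. For small $\theta>0$ we have $S\lesssim_ue^{2\theta(x-X_J)}$. By the second bound in \eqref{hbound} and the assumption on $z$, the space integral of the second term is $O_u(e^{-\theta(X_J-Z)})$.
\end{proof}

\subsubsection*{Step 2: Decay ahead of a barrier}
Let $(t_0,x_0)$ satisfy $M(t_0,x_0)\le\eta^2$. The \emph{splitting at} $(t_0,x_0)$ is the one for which $r(t_0)$ is $v(t_0)$ times a nondecreasing cutoff, equal to $0$ for $x\le x_0$ and to $1$ for $x\ge x_0+1$.

\begin{lemma}\label{lemahead}
There is an absolute constant $C_0$ with the following property. Let $Z$ be Lipschitz on $[t_0,\infty)$, with $\dot Z\ge9/10$, $Z(t_0)\ge x_0+1$, and $M(t,Z(t))\le\alpha$ for $t\ge t_0$. Let $t_0$ be large. If $M(t_1,Z(t_1))\ge\eta^2$, then on $[t_0,t_1]$
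\begin{equation}\label{ahead1}
\|r\|_{L^2}\le\eta+o(1),\qquad\int_{x>Z}e^{3(x-Z)/2}z^2\le C_0^2 .
\end{equation}
Consequently, for all $t\ge t_0$ and $L\ge0$,
\begin{equation}\label{ahead2}
M(t,Z(t)+L)^{1/2}\le2\eta+C_0e^{-3L/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega(\xi)$ be smooth and nondecreasing, with $\omega=0$ for $\xi\le0$ and $\omega=e^{3\xi/4}$ for $\xi\ge1$. Let $W(\xi)=\int_0^\xi\omega^2\lesssim\omega^2$, and evaluate both at $\xi=x-Z(t)$. From \eqref{eqz},
\[
\frac d{dt}\int Wz^2=-3\int(\omega z)_x^2+\int\big(2\omega'^2-\omega\omega''-\dot Z\omega^2\big)z^2+2\int(Wz)_x\big(f(v)-f(r)\big).
\]
Suppose $\|r\|_{L^2}^2\le\alpha$. Then $v$, $r$ and $z$ have mass $O(\alpha)$ in $\xi>0$. For $\xi\ge1$ the coefficient in the second integral is at most $(\frac9{16}-\frac9{10})\omega^2$. Since $|f(v)-f(r)|\lesssim(|v|+|r|)|z|$, the last integral is $O(\sqrt\alpha)(\|\omega z\|_{H^1}^2+1)$. Therefore
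\[
\frac d{dt}\int Wz^2\le-\nu\int Wz^2+C .
\]
As $Wz^2=0$ at time $t_0$, the second bound in \eqref{ahead1} holds as long as $\|r\|_{L^2}^2\le\alpha$. Lemma \ref{lemr} then gives the first bound, and a continuity argument proves \eqref{ahead1}. Estimate \eqref{ahead2} follows at times when $M(t,Z(t))\ge\eta^2$, and it is trivial at the other times.
\end{proof}

\subsubsection*{Step 3: Acceleration of the leading soliton}
With this $C_0$, Proposition \ref{propcorner} provides absolute constants $L_0$ and $B_2$. Fix $L_1\ge L_0+1$ so large that
\begin{equation}\label{L1}
\|w-Q_c\|_{L^2_a}\le1,\quad|c-1|\le\tfrac1{25}\quad\Longrightarrow\quad\|w\|_{L^2(L_1,\infty)}\le\tfrac12\sqrt\alpha .
\end{equation}
Then fix an absolute constant $B\geq 1$ so large that
\begin{equation}\label{defB}
\int_{-D}^\infty w^2\le(B_1+B_2)(D+L_1)^3\ \text{ for all }D\ge1\quad\Longrightarrow\quad\int_{y<1}e^{y/25}w^2\le\frac B4 .
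\end{equation}

\begin{lemma}\label{lemaccel}
There are absolute constants $\gamma,\e_0\in(0,\frac1{25})$ such that the following holds when $\eta$ and $\delta$ are below an absolute threshold and $t_*$ is large. Suppose that $v=r+z$ as in Step 1, with
\[
\|r(t_*)\|_{L^2}\le2\eta,\qquad\|z(t_*,x_*+\cdot)-Q^0\|_{L^2_a}\le\e_0,\qquad\int_{y<1}e^{y/25}v(t_*,x_*+y)^2dy\le\frac B2 .
\]
Then there are $t_1\in(t_*,\infty]$ and $C^1$ functions $c$, $X$ with $|X(t_*)-x_*|\le1$ such that, for finite $t\in[t_*,t_1]$,
\begin{equation}\label{accel1}
\begin{gathered}
\dot X\ge\tfrac9{10},\qquad|c-1|\le\gamma,\qquad\|z(t,X+\cdot)-Q_c\|_{L^2_a}\le1,\\
\|r(t)\|_{L^2}=\|r(t_*)\|_{L^2}+o(1),\qquad\int Q_c(y)\,v(t,X+y)\,dy=\int Q_c^2 .
\end{gathered}
\end{equation}
Moreover, with $\cB(t)=\int_{y<0}e^{y/25}v(t,X(t)+y)^2dy$, one of the following holds:
\begin{itemize}
\item[(a)] $t_1=\infty$, and $(H_{J+1})$ holds with $(\tilde c_{J+1},X_{J+1})=(c,X)$;
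\item[(b)] $t_1<\infty$, and $c(t_1)=1+\gamma$ or $\cB(t_1)=B$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $y=x-X(t)$, $Q=Q_{c(t)}(y)$, $z=Q+\e$ and $w=\e+r=v-Q$. Let $\zeta(y)=\int_{-\infty}^y\partial_cQ^0_c|_{c=1}$. We choose $c$ and $X$ by the implicit function theorem so that
\begin{equation}\label{ortho}
\int Qw\,dy=0,\qquad\int\zeta\e\,dy=0 .
\end{equation}
This is possible while $c-1$, $\|\e\|_{L^2_a}$ and $\|r\|_{L^2}$ are small, because $\int QQ'=0$, $\int Q\partial_cQ\sim1$ and $-\int\zeta Q'\sim1$. Put
\[
\fe=\|\e\|_{L^2_a},\quad\varrho=\|e^{-|y|/10}r\|_{L^2},\quad\fF=\int Qw^2,\quad m=|\dot X-c|+|\dot c|,\quad b=\Big|\int Qh\Big| .
\]
We take $\eta,\delta\ll\e_0\ll\gamma\ll e_0\ll1/B$, so that $|c-1|+|X-x_*|+\fe\lesssim\e_0$ at time $t_*$. Let $t_1$ be the end of the maximal interval on which
\begin{equation}\label{boot}
\fe\le e_0,\qquad|c-1|\le\gamma,\qquad\cB\le B,\qquad\|r\|_{L^2}\le3\eta .
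\end{equation}
Below, $\mu$ denotes constants that can be made as small as we wish by decreasing $e_0$.

\smallskip\noindent\emph{The nonlinear terms.} We have $\int_{y<0}e^{y/25}\e^2\lesssim B$. H\"older's inequality gives
\begin{equation}\label{holder}
\int_{y<0}e^{2y/25}\e^2\lesssim B\,\fe^{4/53},\qquad\text{and so}\qquad\fF\lesssim B\,\fe^{4/53}+\varrho^2\le\mu .
\end{equation}
Since $2a=\frac{51}{50}+\frac2{25}$ and $\sqrt c\le\frac{51}{50}$, Cauchy--Schwarz yields
\begin{equation}\label{key}
\|\e^2\|_{L^1_a}\lesssim\fe^2+\Big(\int Q\e^2\Big)^{1/2}\Big(\int_{y<0}e^{2y/25}\e^2\Big)^{1/2}\le\mu\big(\fe+\varrho+\fF^{1/2}\big).
\end{equation}
This is where $a>1/2$ is needed. Let $\cL=\partial_y(-\partial_y^2+1-6Q^0)$. Equation \eqref{eqz} reads
\begin{equation}\label{eqeps}
\partial_t\e=\cL\e+\partial_yG+(\dot X-c)Q'-\dot c\,\partial_cQ,
\end{equation}
where
\[
G=\big(\dot X-1+6Q^0-f'(Q)\big)\e-\big[f(Q+\e+r)-f(r)-f(Q)-f'(Q)\e\big].
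\]
The square bracket is $O(\e^2+|r|Q+|r||\e|)$. So by \eqref{key},
\begin{equation}\label{Gbound}
\|G\|_{L^1_a+L^2_a}\lesssim\varrho+\mu\big(\fe+\fF^{1/2}+m\big).
\end{equation}

\smallskip\noindent\emph{The modulation parameters.} Differentiate the first condition in \eqref{ortho}, using \eqref{forced} and $Q'''+f'(Q)Q'=cQ'$. We get
\begin{equation}\label{cdot}
\dot c\int(Q-w)\,\partial_cQ=\int Q'\cN-(\dot X-c)\int Q'w+\int Qh,
\end{equation}
where $\cN=f(Q+w)-f(Q)-f'(Q)w$ lies between $2w^2$ and $4w^2$. The integral on the left is $\sim1$. Hence
\begin{equation}\label{cdotabs}
|\dot c|\lesssim\fF+m(\fe+\varrho)+b .
\end{equation}
Pairing \eqref{eqeps} with $\zeta$ gives $|\dot X-c|\lesssim\fe+\|G\|_{L^1_a+L^2_a}+|\dot c|$. Altogether,
\begin{equation}\label{mbound}
m\lesssim\fe+\varrho+\mu\fF^{1/2}+b .
\end{equation}
We now use the sign of $\cN$. By \eqref{Qfacts}, $Q'\gtrsim Q$ for $y\le-1$. The region $y>-1$ contributes $O(\fe^2+\varrho^2)$ both to $\int Q'\cN$ and to $\fF$. So \eqref{cdot} and \eqref{mbound} give
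\begin{equation}\label{force}
\dot c\ge\nu\fF-C\big(\fe^2+\varrho^2+b+b^2\big).
\end{equation}

\smallskip\noindent\emph{The source terms.} We have $M(t,X)\gtrsim1$. So by \eqref{H3}, $X_J-X$ is uniformly large when $t_*$ is large, and it tends to $\infty$ if $t_1=\infty$. By \eqref{hbound}, $\sup b=o(1)$. Hence $|\dot X-1|\le1/10$. Lemma \ref{lemr} with $Z=X$ now gives the statement on $r$ in \eqref{accel1}, and
\[
\int_{t_*}^{t_1}\varrho^2\,dt\lesssim\eta^2 .
\]
We claim that $\int_{t_*}^{t_1}\int Q_jQ^2\lesssim_u1$ for each $j\le J$. If $c_j\ge2$, this holds because $X_j-X$ grows linearly. If $c_j<2$, we use $Q_j(x)\le Q_j(X)e^{3|y|/2}$. On $|y|<1$, the function $v$ is close to $Q$ in $L^2$, and $v_j\ge v$. Therefore
\[
\int Q_jQ^2\lesssim Q_j(X)\lesssim\int_{|y|<1}Q_jv_j^2,
\]
and the claim follows from \eqref{H2}. By \eqref{hbound} we conclude that $\int_{t_*}^{t_1}b\,dt=o(1)$.

\smallskip\noindent\emph{Closing the estimates.} Let $\Pi$ be the projection of Lemma \ref{lemPW}. By \eqref{ortho}, $\|\Pi\e\|_{L^2_a}\lesssim\varrho+\mu\fe$. Also $(1-\Pi)Q'$ and $(1-\Pi)\partial_cQ$ have norm at most $\mu$ in $L^2_a$. Apply Duhamel's formula to \eqref{eqeps}, and use Lemma \ref{lemPW}, \eqref{Gbound} and \eqref{mbound}. With $k(t)=t^{-3/4}e^{-\nu t}$, we obtain
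\begin{equation}\label{duhamel}
\fe(t)\lesssim\e_0e^{-\nu(t-t_*)}+\varrho(t)+\int_{t_*}^tk(t-t')\big(\varrho+b+\mu\fe+\mu\fF^{1/2}\big)(t')\,dt' .
\end{equation}
Young's inequality gives $\int_{t_*}^t\fe^2\lesssim\e_0^2+\mu\int_{t_*}^t\fF$. Inserting this in \eqref{force}, we find
\[
c(t)-1\ge\frac\nu2\int_{t_*}^t\fF-C\e_0 .
\]
Thus $c\ge1-\gamma/2$ and $\int_{t_*}^{t_1}\fF\lesssim\gamma$. Since $k\in L^1\cap L^{5/4}$ and $\fF\le1$, \eqref{duhamel} now gives $\sup\fe\lesssim\e_0+\gamma^{1/5}\ll e_0$. So if $t_1<\infty$, the only conditions in \eqref{boot} that can be saturated are those listed in (b).

\smallskip\noindent\emph{The case $t_1=\infty$.} Here $\fe$, $\varrho$, $\fF^{1/2}$ and $m$ are square integrable in time, which is \eqref{H2} for $j=J+1$. By \eqref{cdotabs}, $\dot c$ is integrable, so $c$ converges.

If $J\ge1$, then $c_J\ge9/10$ because $X\le X_J$, so the last assertion of Lemma \ref{lemr} applies. Fix $L$ and $t'<t''$, and use \eqref{katosmall} with $Y(t)=X(t'')-L-(t''-t)/2$. With \eqref{hbound} this gives
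\[
M_r(t'',X(t'')-L)\le\int\Theta_{Y(t')}\,r(t')^2+C_u\|\beta\|_{L^2(t',\infty)} .
\]
As $t''\to\infty$ we have $Y(t')\to+\infty$. Letting then $t'\to\infty$, we see that $M_r(t,X(t)-L)\to0$ for every $L$. In particular $\varrho\to0$.

The integral in \eqref{duhamel} is the convolution of an $L^{5/4}$ function with an $L^5$ function, so it tends to $0$. Hence $\fe\to0$, which proves \eqref{H3} for $v_{J+1}=w$. Finally $b\to0$, so $m\to0$ by \eqref{holder} and \eqref{mbound}. This proves (a).
\end{proof}

\subsubsection*{Step 4: From a breakthrough to a soliton}
The constants $\gamma$ and $\e_0$ are now fixed. In this step we choose $\Lambda$ large, and then $\eta$ small. We put $\ell=10/\eta$ and require $\delta\le\eta$. Given $(t_0,x_0)$ and $\sigma>0$, consider the property
\[
P(\sigma):\qquad M\big(t,\,x_0+\ell\sigma^{-1/2}+\sigma(t-t_0)\big)\le\alpha\sigma^{3/2}\quad\text{for all }t\ge t_0 .
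\]
We call $(t_0,x_0,\sigma)$ a \emph{breakthrough} if $P(\sigma)$ fails, while
\begin{equation}\label{post}
M(t_0,x_0)\le\eta^2\sigma^{3/2},\qquad M(t,x_0)\le\alpha\sigma^{3/2}\quad\text{for }T\le t\le t_0 .
\end{equation}
These notions are invariant under \eqref{scaling}. A speed $\bar\sigma>0$ is \emph{attained} if there is a sequence of breakthroughs with $t_0\to\infty$ and $\sigma\ge\bar\sigma$. Property $P(\sigma)$ holds as soon as $\alpha\sigma^{3/2}\ge\sup_t\|v\|_{L^2}^2$, so attained speeds are bounded.

Let $\bar\sigma$ be attained, and take a corresponding sequence. We omit its index and pass to subsequences freely. Let $\sigma_*$ be the supremum of the $\sigma'$ for which $P(\sigma')$ fails. Failure is an open condition, so $\sigma_*>\sigma\ge\bar\sigma$ and $P(\sigma')$ holds for all $\sigma'\ge\sigma_*$. We may assume that $\sigma_*$ converges. We then change units so that $\sigma_*=1$. Now \eqref{post} holds with $\sigma=1$. We use the splitting $v=r+z$ at $(t_0,x_0)$, and we move the origin to this point.

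Define the front $\xi(t)=\sup\{x:M(t,x)\ge\alpha/2\}\in[-\infty,\infty)$. It is upper semicontinuous. Apply \eqref{ahead2} to the line in $P(1)$ and, after a further change of units, to the line in $P(4)$. For an absolute $L$ we get
\begin{equation}\label{twolines}
\xi(t)\le\min\big(t+\ell,\ 4t+\ell/2\big)+L\qquad(t\ge0).
\end{equation}
Choose $\lambda\in(0,\eta]$ such that $P(1-\lambda)$ fails. Then $\xi(t)\ge(1-\lambda)t+\ell$ for some $t\geq 0$. Let $t_2$ be the first such time. By \eqref{twolines}, $t_2\ge\ell/10=1/\eta$. Again by \eqref{twolines}, $\xi(t)-(1+\lambda)t$ attains its maximum over $[t_2,\infty)$ at some $t_3$. Put
\[
Z(t)=\xi(t_3)+(t-t_3)+\lambda|t-t_3| .
\]
For $t\ge t_2$ we have $Z\ge\xi$ by the choice of $t_3$. In particular $Z(t_2)\ge(1-\lambda)t_2+\ell$, so $Z(t)\ge(1-\lambda)t+\ell>\xi(t)$ for $0\le t<t_2$. Thus
\[
M(t,Z(t))\le\alpha/2\quad(t\ge0),\qquad M(t_3,Z(t_3))=\alpha/2 .
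\]
Lemma \ref{lemahead} gives \eqref{ahead1} on $[0,t_3]$, and \eqref{ahead2} for $t\ge0$.

A profile of $v$ at $(t_3,Z(t_3))$ therefore satisfies the hypotheses of Proposition \ref{propcorner}. Indeed, \eqref{ahead2} shows that a mass of at most $4\eta^2$ is lost at $+\infty$. Times before $t_3-1/\eta$ are covered by the monotonicity of $Z$ and by \eqref{post}. Transferring the conclusion back to $v$, we obtain $t_*\in[0,t_3]$ and $x_*$ with $|x_*-Z(t_*)|\le L_0$, such that
\[
\|z(t_*,x_*+\cdot)-Q^0\|_{L^2_a}\lesssim e^{a\Lambda}(e^{-\Lambda}+\eta)+e^{-\Lambda/5}+\Lambda^{3/2}e^{-a\Lambda}+o(1).
\]
The first term comes from $|y|<\Lambda$. The second comes from $y>\Lambda$ and \eqref{ahead1}. The third comes from $y<-\Lambda$ and the bound $B_2D^3$. We choose $\Lambda$, and then $\eta$, so that the left side is at most $\e_0$. By \eqref{ahead1} and \eqref{defB}, the other hypotheses of Lemma \ref{lemaccel} also hold far along the sequence.

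\subsubsection*{Step 5: Conclusion}
Assume that $(H_{J+1})$ cannot be achieved. We claim that $(1+\gamma/2)\bar\sigma$ is attained.

We continue in the setting of Step 4. Alternative (b) of Lemma \ref{lemaccel} must occur. We have
\begin{equation}\label{past}
M(t,X(t_1)+L_1)\le\alpha\qquad\text{at all times }t\le t_1 .
\end{equation}
For $t\ge t_*$ this follows from \eqref{accel1} and \eqref{L1}. For earlier times it follows from $X(t_1)+L_1\ge Z(t_*)$, the monotonicity of $Z$, and \eqref{post}.

Let $\sigma_1=1+\gamma/2$. By \eqref{accel1} and \eqref{ahead1}, there is $A_0=A_0(\eta,\gamma)\ge L_1$ such that
\[
M(t_1,X(t_1)+A_0)^{1/2}\le\eta+o(1)+Ce^{-aA_0}\le\eta\,\sigma_1^{3/4}.
\]
So $(t_1,X(t_1)+A_0,\sigma_1)$ satisfies \eqref{post}.

Suppose that $P(\sigma_1)$ holds at this point along a subsequence. Let $\varphi$ be a profile of $v$ at $(t_1,X(t_1)+L_1)$. By \eqref{past} and $P(\sigma_1)$, it satisfies the hypotheses of Proposition \ref{propslow} with
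\[
A=A_0+\ell,\qquad L=L_1,\qquad\sigma=\sigma_1,\qquad c=1+\gamma .
\]
These numbers are absolute, and we fix $\delta_0$ so that the proposition applies. Its first conclusion and \eqref{defB} give $\cB(t_1)\le B/4+o(1)$. Its second conclusion and the last identity in \eqref{accel1} exclude $c(t_1)=1+\gamma$. This contradicts (b). Hence $(t_1,X(t_1)+A_0,\sigma_1)$ is a breakthrough. In the original units its speed is $\sigma_1\sigma_*\ge(1+\gamma/2)\bar\sigma$, which proves the claim.

Since attained speeds are bounded, the claim shows that no speed is attained. Suppose now that $M(t,\sigma't)\not\to0$ for some $\sigma'>0$. For small $\sigma$ we then have $\limsup M(t,2\sigma t)>\alpha\sigma^{3/2}$, so $P(\sigma)$ fails at every point. For any $t_0$, \eqref{post} holds when $x_0$ is large, because $v([T,t_0])$ is compact in $L^2$. So $\sigma$ is attained, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm2} and of the corollaries}\label{secend}
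Apply Proposition \ref{propind} repeatedly, and let $N\le\infty$ be the number of solitons produced. The bound on their total mass follows from \eqref{masslimit}. In particular $c_j\to0$ if $N=\infty$. Replacing $\tilde c_j(t)$ by $c_j$ changes $Q_j$ by $o(1)$ in $H^1$. Each $v_J$ is bounded in $H^1$, so decay in $L^2$ on a half-line implies decay in $L^\infty$ there.

If $N<\infty$, then $M_{v_N}(t,\sigma t)\to0$ for every $\sigma>0$, which is (i) with $N(t)=N$. For small $\sigma$ the solitons tend to $0$ uniformly on $x\le\sigma t$. So (ii) follows from (i) and Theorem \ref{thm1}.

Let $N=\infty$. By \eqref{H3}, $v_J\to0$ in $L^2\cap L^\infty(x>2c_Jt)$. Assume \eqref{D}. For $J'>J$ we have $v_J=v_{J'}+\sum_{J<j\le J'}Q_j$, and these solitons diverge from one another. Hence
\[
\limsup_{t\to\infty}\|v_J(t)\|_{L^\infty(x>2c_{J'}t)}\le\|Q_{c_{J+1}}\|_{L^\infty}.
\]
Letting $J'\to\infty$ and using Theorem \ref{thm1}, we get the same bound on the whole line. Its right side tends to $0$ as $J\to\infty$. Both (i) and (ii) follow if $N(t)$ increases slowly enough. \qed

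\begin{proof}[Proof of Corollary \ref{cor1}]
Multiplying $u$ by a constant, we may assume $f''(0)=6$. Define $\tilde f$ by $\tilde f(0)=\tilde f'(0)=0$ and $\tilde f''=6+\vartheta\,(f''-6)$. Here $0\le\vartheta\le1$ is an even cutoff with small support, equal to $1$ near $0$. Then $\tilde f\in\cF_{\delta_0}$ satisfies \eqref{D} and agrees with $f$ near $0$. By the conservation laws, a solution for $\tilde f$ with small $H^1$ data stays small in $L^\infty$. Its solitons are small too. So both are solutions for $f$, and Theorem \ref{thm2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $\int Q_c\partial_cQ_c>0$, the soliton is orbitally stable \cite{Wei,BSS}. That is, $\sup_t\inf_{x_0}\|u(t)-Q_c(\cdot-x_0)\|_{H^1}\to0$ as $u_0\to Q_c$ in $H^1$. By Theorem \ref{thm2}, $\|u(t)\|_{L^\infty}$ tends to $\|Q_{c_1}\|_{L^\infty}$, or to $0$ if $N=0$. So $N\ge1$ and $c_1$ is close to $c$. Then $\sum_{j\ge2}c_j^{3/2}\lesssim\|u_0\|_{L^2}^2-\|Q_{c_1}\|_{L^2}^2$ is small.
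\end{proof}

\appendix
\section{Auxiliary lemmas}

We first record the Lax pair at the regularity of a KdV limit.

\begin{lemma}[Decaying solutions of the Lax pair]\label{lemweyl}
Let $q$ be a KdV limit and $\kappa\in[1/2,1]$. There is a real solution $\psi=\psi_\kappa$ of $-\psi_{xx}-q\psi=-\kappa^2\psi$, exponentially decaying at $+\infty$, with $\psi$ and $\psi_x$ continuous in $(t,x)$, that has the following properties.
\begin{itemize}
\item[(i)] If $M_q(t,x_0)\le2\alpha$, then $\psi(t)>0$ on $[x_0,\infty)$, and $p=\kappa+\psi_x/\psi$ satisfies $\|p(t)\|_{H^1(x_0,\infty)}\lesssim M_q(t,x_0)^{1/2}$.
\item[(ii)] $\psi_t+(4\kappa^2+2q)\psi_x-q_x\psi=0$.
\item[(iii)] On a time interval on which $\psi(t)$ has a zero, the largest zero $x_\kappa(t)$ is continuous, and $\int_{x_\kappa}^\infty\psi^2$ is nonincreasing. If $x_\kappa$ stays in a bounded open interval $I$ during $[t,t']$, then $|x_\kappa(t')-x_\kappa(t)|\le\int_t^{t'}(4+2\|q\|_{L^\infty(I)})$.
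\end{itemize}
\end{lemma}

\begin{proof}
If $M_q(t,x_0)\le2\alpha$, the equation $p(x)=\int_x^\infty e^{2\kappa(x-x')}(q+p^2)\,dx'$ has a unique small solution in $H^1(x_0,\infty)$, by contraction. Then $\exp\int(p-\kappa)$ solves the eigenvalue equation, and it extends to $\R$. This gives (i), and determines $\psi(t)$ up to a positive factor.

On a compact time interval we fix this factor as follows. Take a bump function $\vartheta\geq 0$ of integral $1$, supported far to the right, and require
\begin{equation}\label{norm}
\frac d{dt}\int\vartheta\log\psi=-\int\vartheta'q+\int\vartheta\,(4\kappa^2+2q)(\kappa-p).
\end{equation}
By compactness and uniqueness, $\psi$ and $\psi_x$ depend continuously, locally uniformly in $x$, on $q$ in the weak topologies of $L^2(-D,\infty)$.

Let $q^\e$ be a space-time mollification of $q$. It solves KdV with right side $g_x$, where $g=3(q^\e)^2-3(q^2)^\e$. For all $T$ and $D$, $g\to0$ in $L^1([-T,T]\times(-D,\infty))$. Let $\psi^\e$ be the corresponding solution, and let $\cE$ be the left side of (ii) for $(q^\e,\psi^\e)$. The Lax identity gives $(-\partial_x^2-q^\e+\kappa^2)\cE=g_x\psi^\e$. Hence
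\[
\psi^\e\cE_x-\psi^\e_x\cE=-g\,(\psi^\e)^2-2\int_x^\infty g\,\psi^\e\psi^\e_x .
\]
Condition \eqref{norm} says that $\int\vartheta\,\cE/\psi^\e=0$. So on the support of $\vartheta$ and to its right, $|\cE|\lesssim(1+|x|)\psi^\e\|g\|_{L^1(0,\infty)}$. To the left, we use that $\cE$ and $\cE_1=\cE_x+g\psi^\e$ solve
\[
\partial_x\cE=\cE_1-g\psi^\e,\qquad\partial_x\cE_1=(\kappa^2-q^\e)\cE+g\psi^\e_x .
\]
It follows that $\cE\to0$ in $L^1_tL^\infty(-D,\infty)$. This proves (ii). Since (ii) determines the factor up to a constant, the constructions on different time intervals fit together.

For (iii), zeros are simple and there are none far to the right. So the largest zero is continuous, and it is the locally uniform limit of the largest zero $x^\e$ of $\psi^\e$. We have $\dot x^\e=4\kappa^2+2q^\e-\cE/\psi^\e_x$, evaluated at $x^\e$. Moreover
\[
\partial_t(\psi^\e)^2=\partial_x\big[4(\psi_x^\e)^2+(2q^\e-8\kappa^2)(\psi^\e)^2\big]+2\cE\psi^\e,
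\]
so that $\frac d{dt}\int_{x^\e}^\infty(\psi^\e)^2\le2\int_{x^\e}^\infty\cE\psi^\e$. Both claims follow as $\e\to0$.
\end{proof}

The second lemma concerns the linearized KdV operator $\cL=\partial_y(-\partial_y^2+1-6Q^0)$ on $L^2_a$. Its generalized kernel is spanned by $\partial_yQ^0$ and $\partial_cQ^0_c|_{c=1}$. The associated spectral projection $\Pi$ is given by pairing with $Q^0$ and $\zeta=\int_{-\infty}^y\partial_cQ^0_c|_{c=1}$. Pego and Weinstein \cite[Theorem 4.2]{PW} proved that, for $0<a<1/\sqrt3$ and some $\nu>0$,
\begin{equation}\label{PW}
\|e^{t\cL}(1-\Pi)w\|_{L^2_a}\lesssim e^{-2\nu t}\|w\|_{L^2_a}\qquad(t\ge0).
\end{equation}

\begin{lemma}[Smoothing in weighted spaces]\label{lemPW}
For $t>0$,
\[
\|e^{t\cL}(1-\Pi)\partial_yG\|_{L^2_a}\lesssim t^{-3/4}e^{-\nu t}\|G\|_{L^1_a+L^2_a}.
\]
\end{lemma}

\begin{proof}
Let $\cL_0=-\partial_y^3+\partial_y$. After conjugation by $e^{ay}$, its symbol has real part $-3a\xi^2-a(1-a^2)$. So for $t\le1$, the operator $e^{t\cL_0}\partial_y$ has norm $O(t^{-1/2})$ on $L^2_a$, and $O(t^{-3/4})$ from $L^1_a$ to $L^2_a$. Since $\cL=\cL_0-6\partial_y(Q^0\,\cdot)$, Duhamel's formula and Gronwall's lemma give the same bounds for $e^{t\cL}\partial_y$. For $t\ge1$, combine the bound at time $1$ with \eqref{PW}.
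\end{proof}

\end{document}
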